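\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}

\begin{document}
\title{On the blow-up set of extremal solutions in convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the extremal solution $u^*$ of $-\Delta u=\lambda f(u)$ with zero Dirichlet data in a smooth bounded convex domain of $\R^N$, where $f$ is positive, increasing, convex and superlinear. This solution is bounded when $N\le 9$. Brezis asked whether its blow-up set, if not empty, must be a single point. We show that the answer is negative in every dimension in which blow-up can occur: for all $N\ge10$ and $k\ge2$ there are a uniformly convex domain and a smooth nonlinearity for which $u^*$ blows up at exactly $k$ points. We also show that for $N\ge8$ a smooth stable solution in a uniformly convex domain can have any number of nondegenerate maxima, in contrast with the planar theorem of Cabr\'e and Chanillo. The stability of the singular solutions comes from an improved Hardy inequality.
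\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^N$ be a smooth bounded domain and consider
$$
\left\{\begin{array}{cl}
-\Delta u=\lambda f(u) &\mbox{in }\Omega,\\
u>0&\mbox{in }\Omega,\\
u=0&\mbox{on }\partial\Omega,
\end{array}\right.\eqno(P_\lambda)
$$
where $\lambda>0$ and
\begin{equation}\label{hyp}
f\in C^\infty([0,\infty))\mbox{ is positive, increasing and convex},\qquad \lim_{t\to\infty}\frac{f(t)}{t}=\infty .
\end{equation}
For $f(u)=e^u$ this is the Gelfand model of thermal ignition; see \cite{JL}, \cite{BV} and the book \cite{Du}.

There is $\lambda^*\in(0,\infty)$ such that $(P_\lambda)$ has a smooth minimal solution $u_\lambda$ for $\lambda<\lambda^*$ and no weak solution for $\lambda>\lambda^*$. The increasing limit $u^*=\lim_{\lambda\nearrow\lambda^*}u_\lambda$ is a weak solution of $(P_{\lambda^*})$, called the extremal solution \cite{BCMR}. Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS} proved that it is bounded if $N\le9$. For $N\ge10$ its blow-up set, the set of points near which $u^*$ is unbounded, may be nonempty. Brezis \cite{B} asked for a description of this set, and in particular whether it is one point when $\Omega$ is convex. This is so in a ball, and also for the singular extremal solutions found by D\'avila and Dupaigne \cite{DD} in perturbations of a ball. Unbounded extremal solutions were recently constructed on thin ellipsoids by Yu and Zhou \cite{YZ}, and on every smooth bounded convex domain of dimension at least ten in \cite{Pre}, with $f$ adapted to the domain. The results of Wang \cite{W} and of Figalli and Franceschini \cite{FF} bound the dimension of the blow-up set, but do not count its points.

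A related question concerns smooth solutions. Cabr\'e and Chanillo \cite{CC} proved that a positive semi-stable solution in a uniformly convex planar domain has only one critical point. Many maxima can occur in nonconvex domains \cite{GG}, even if the boundary has positive mean curvature \cite{DG}, and solutions in convex domains can have nonconvex superlevel sets \cite{HNS}. We know of no earlier stable solution with two strict maxima in a convex domain.

In this paper we answer the question of Brezis in the negative. For every $N\ge10$ and every $k$ we find a smooth uniformly convex domain and a function $f$ satisfying (\ref{hyp}) such that $u^*$ blows up at exactly $k$ points (Theorem \ref{main}). By \cite{CFRS} the range of dimensions is optimal. We first show that for $N\ge8$ a minimal solution in such a domain can have exactly $k$ maximum points, with $f$ a quadratic polynomial (Theorem \ref{peaks}). Here uniformly convex means that all principal curvatures of the boundary are positive.

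To recognize a singular extremal solution we follow the approach of Moradifam \cite{M} to the fourth order MEMS problem. One corrects an explicit singular profile so that it fits the problem, pays for the correction with the remainder term of an improved Hardy type inequality obtained from a Bessel pair \cite{GM}, and concludes by comparison. In \cite{M} the setting is radial and a sub-solution suffices. Here there are $k$ profiles without radial symmetry, and we correct them to an exact solution. The remainder term absorbs both the corrections and the interaction between the profiles. When $N=10$ the classical Hardy inequality leaves no room for either.

The maxima are produced in a slowly varying convex domain whose cross-sections are close to a fold. The idea of exploiting such a fold was used to obtain stable planar solutions with a nonconvex superlevel set in a 2026 preprint of Y.~R.-Y.~Zhang, which we quote from memory. The new point in Section 2 is a deformation that changes the maximum of the solution by an amount of order $\rho^3$ but moves the fold only by $O(\rho^{N-1})$.

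We begin with the notion of stability that we use. Throughout, $N\ge8$.

\begin{definition}
A solution $v$ of $-\Delta v=f(v)$ in $\Omega$ is {\it strictly stable} if for some $c>0$
\[
\int_\Omega|\nabla\varphi|^2-f'(v)\varphi^2\ge c\int_\Omega\varphi^2\qquad\mbox{for all }\varphi\in C_c^\infty(\Omega).
\]
\end{definition}

The next lemma is a form of the criterion of Brezis and V\'azquez \cite{BV}.

\begin{lemma}\label{comp}
Let $f\in C^1(\R)$ be convex and let $v\in H^1_0(\Omega)$ be a strictly stable solution of $-\Delta v=f(v)$. Assume $|f(v)|+|f'(v)|\le C\,{\rm dist}(x,\Sigma)^{-2}$ for a finite set $\Sigma$.
\begin{enumerate}
\item If $w\in H^1_0(\Omega)$, $f(w)\in L^2(\Omega)$ and $-\Delta w\ge f(w)$, then $v\le w$.
\item If $f$ satisfies (\ref{hyp}) and $v$ is positive and unbounded, then $\lambda^*=1$ and $u^*=v$.
\end{enumerate}
\end{lemma}
{\bf Proof.} By Hardy's inequality, the stability inequality extends to $H^1_0(\Omega)$. For $\varphi=(v-w)^+$, convexity gives
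\[
\int_\Omega|\nabla\varphi|^2\le\int_\Omega(f(v)-f(w))\varphi\le\int_\Omega f'(v)\varphi^2 ,
\]
so $\varphi=0$. In the second case it follows that $(P_1)$ has no bounded solution, so $\lambda^*\le1$. Since $v$ is a weak solution, $\lambda^*=1$. Monotone iteration gives $u_\lambda\le v$ for $\lambda<1$, hence $u^*\le v$. Then $f(u^*)\in L^2$ and $u^*\in H^1_0$, and the first part gives $v\le u^*$. $\Box$

\section{The problem on a cross-section}

Let $m=N-2\ge6$, let $B$ be the unit ball of $\R^m$, and set $\mathcal X=W^{2,2m}(B)\cap H^1_0(B)\subset C^1(\overline B)$. Given $\delta$, $M$ and $\omega\in C(\overline B)$, we look for $(a,\mu)\in\mathcal X\times\R$ with
\begin{equation}\label{cross}
-\Delta a+(|z|+\omega-\mu)a=\delta(1+a^2)\ \mbox{ in }B,\qquad a(0)=M .
\end{equation}
Suppose $\mathcal L$ is $-\Delta$ plus a bounded potential and has first Dirichlet eigenvalue $0$, and let $a_0\in\mathcal X$ be positive. The first eigenfunction is simple and positive, so by the Fredholm alternative
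\begin{equation}\label{border}
(b,\nu)\mapsto(\mathcal Lb-\nu a_0,\ b(0))\quad\mbox{is an isomorphism }\mathcal X\times\R\to L^{2m}(B)\times\R .
\end{equation}

\begin{lemma}\label{fold}
There are $\delta,M_*>0$ and a solution $(a_*,\mu_*)$ of (\ref{cross}) with $\omega=0$ and $M=M_*$, such that $a_*>0$ in $B$, $a_*$ has negative outer normal derivative, and the kernel of
\[
\mathcal L:=-\Delta+|z|-\mu_*-2\delta a_*
\]
contains a positive function $\phi\in\mathcal X$ with $\phi(0)=1$.
\end{lemma}
{\bf Proof.} Let $(\phi_0,\mu_0)$ be the first eigenpair of $-\Delta+|z|$, with $\phi_0(0)=1$. For $\delta=0$ the pair $(M\phi_0,\mu_0)$ is a solution. Let $J\subset(0,\infty)$ be a compact interval. By (\ref{border}) and the implicit function theorem, for $M\in J$ and small $\delta$ there is a smooth family of solutions with $a=M\phi_0+O(\delta)$ and $\partial_Ma=\phi_0+O(\delta)$ in $\mathcal X$. By Hopf's lemma for $\phi_0$, both functions are positive and have negative normal derivative. Testing (\ref{cross}) with $\phi_0$ gives
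\[
\mu=\mu_0-\delta\,\frac{M\int\phi_0^3+M^{-1}\int\phi_0}{\int\phi_0^2}+O(\delta^2).
\]
Choose $J$ with the minimum point of the fraction in its interior. For small $\delta>0$ the function $M\mapsto\mu$ then has an interior maximum point $M_*$. Differentiating (\ref{cross}) there shows that $\phi=\partial_Ma$ has the required properties. $\Box$

\medskip
We keep this $\delta$. Fix a smooth radial convex function $\Theta\ge|z|$ on $\R^m$ that equals $|z|$ for $|z|\ge1$, and put
\[
\omega_\rho(z)=\rho\,\Theta(z/\rho)-|z|,\qquad\rho>0 .
\]
Then $0\le\omega_\rho\le C\rho$, and $\omega_\rho$ is supported in $\{|z|\le\rho\}$. The function $\rho\,\Theta(z/\rho)$ is jointly convex in $(z,\rho)$.

\begin{theorem}\label{ridge}
There are $M_0>0$, a compact interval $I=[\rho_1,\rho_2]\subset(0,1)$ with $\rho_1<\rho_2$, and solutions $a(z;M,\rho)$, $\mu(M,\rho)$ of (\ref{cross}) with $\omega=\omega_\rho$, defined for $M$ near $M_0$ and $\rho\in I$ and smooth in all variables, such that
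\begin{enumerate}
\item $a>0$ in $B$, and $-\Delta+|z|+\omega_\rho-\mu-2\delta a$ has positive first Dirichlet eigenvalue;
\item $\partial_\rho^2\mu(M_0,\rho)<0$ for $\rho\in I$.
\end{enumerate}
\end{theorem}
{\bf Proof.} By (\ref{border}), the pair $(a_*,\mu_*)$ continues to solutions depending smoothly on $(M,\omega)$ near $(M_*,0)$. They are positive, being $C^1$ close to $a_*$. For $\omega=\omega_\rho$ the coefficients are smooth, so $a$ is smooth in $(z,M,\rho)$.

Let $P$ solve $-\Delta P=\omega_\rho a$ in $B$ with $P=0$ on $\partial B$. Green's representation and scaling give, as $(M,\rho)\to(M_*,0)$,
\[
0\le P\le C\rho^3(1+|z|/\rho)^{2-m},\qquad P(0)=\kappa\rho^3+o(\rho^3).
\]
Here $\kappa>0$ is $M_*$ times the Newtonian potential of $\omega_1$ at the origin. In particular $\|P\|_{L^{2m}}=o(\rho^3)$.

For small $s>0$ take
\[
M=M_*-\kappa s^3,\qquad 0.8s\le\rho\le0.9s,\qquad d=\kappa(s^3-\rho^3).
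\]
Thus $d$ is positive and comparable to $s^3$. The following estimates are uniform in $\rho$ as $s\to0$. The differences $b=a-a_*$ and $\nu=\mu-\mu_*$ tend to zero and satisfy
\begin{equation}\label{diff}
\mathcal Lb=\nu a-\omega_\rho a+\delta b^2 .
\end{equation}
Hence $\tilde b=b+P+d\phi$ satisfies
\[
\mathcal L\tilde b-\nu a_*=(\nu+\delta b)b+(|z|-\mu_*-2\delta a_*)P,\qquad\tilde b(0)=o(s^3).
\]
By (\ref{border}),
\[
\|\tilde b\|_{\mathcal X}+|\nu|\le o(1)\|b\|_{L^{2m}}+o(s^3)\le o(1)\|\tilde b\|_{\mathcal X}+o(s^3).
\]
Therefore $\nu=o(s^3)$ and $b=-d\phi+o(s^3)$ in $L^{2m}$. Now test (\ref{diff}) with $\phi$. Since $m\ge6$, we have $\int\omega_\rho a\phi=O(s^{m+1})=o(s^6)$, and so
\begin{equation}\label{muexp}
\mu=\mu_*-\beta(s^3-\rho^3)^2+o(s^6),\qquad\beta=\delta\kappa^2\frac{\int\phi^3}{\int a_*\phi}>0 .
\end{equation}

The linearized operator is $\mathcal L+\omega_\rho-\nu-2\delta b$. Let $\lambda_1$ be its first eigenvalue and $\phi_1>0$ the eigenfunction with $\|\phi_1\|_{L^2}=\|\phi\|_{L^2}$. Then $\phi_1\to\phi$ in $L^2$, and for small $s$
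\[
\lambda_1\int_B\phi\phi_1=\int_B(\omega_\rho-\nu-2\delta b)\phi\phi_1\ge2\delta d\int_B\phi^3+o(s^3)>0 .
\]

The second derivative of $(s^3-\rho^3)^2$ in $\rho$ is $30\rho^4-12s^3\rho$, which exceeds $2s^4$ on $[0.8s,0.9s]$. By (\ref{muexp}), the second difference of $\mu$ at $0.8s$, $0.85s$, $0.9s$ is negative for small $s$. Fix such an $s$ and let $M_0=M_*-\kappa s^3$. Then $\partial_\rho^2\mu(M_0,\cdot)<0$ on some compact subinterval $I$. The inequality $\lambda_1>0$ persists for $M$ near $M_0$. $\Box$

\section{Minimal solutions with several maxima in dimensions $N\ge8$}

We now realize the potential in (\ref{cross}) through the thickness of a thin domain, and turn $\rho$ into a slow space variable.

\begin{lemma}\label{thin}
For every $k\ge1$ there are a smooth bounded uniformly convex domain $\Omega\subset\R^N$, a quadratic polynomial $f$ with positive coefficients, and a smooth strictly stable solution of $(P_1)$ whose set of maximum points is finite and has at least $k$ elements.
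\end{lemma}
{\bf Proof.} {\it Step 1: a convex potential.} Choose disjoint compact intervals $I_1,\dots,I_k$ in the interior of $I$, and smooth functions $\chi_j\ge0$ supported in $I_j$ with $\max\chi_j=1$. For $t\in[1,3]^k$ put
\[
M_t(\rho)=M_0+\eta\sum_jt_j\chi_j(\rho),\qquad W(z,\rho)=\rho\,\Theta(z/\rho)-\mu(M_t(\rho),\rho).
\]
By Theorem \ref{ridge} we can fix $\eta\in(0,M_0)$ so small that $\mu(M_t(\rho),\rho)$ is concave on $I$ for all $t$. Then $W$ is jointly convex. Write $a(z,\rho)=a(z;M_t(\rho),\rho)$ and
\[
\mathcal F(w)=-\Delta_zw+Ww-\delta(1+w^2).
\]
Thus $\mathcal F(a)=0$ and $a(0,\rho)=M_t(\rho)$. All choices and estimates below are uniform in $t$.

Let $\zeta(\cdot,\rho)$ solve $(-\Delta_z+W-2\delta a)\zeta=1$ in $B$ with $\zeta=1$ on $\partial B$. It is smooth and positive by Theorem \ref{ridge}(1). For any function $\theta(\rho)$,
\[
\mathcal F(a+\theta\zeta)=\theta-\delta\theta^2\zeta^2 .
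\]
Fix $\theta_0>0$ with $\delta\theta_0\zeta^2\le1/2$ and $\theta_0\zeta\le\eta/8$. Take a smooth $\theta\ge\theta_0$ that equals $\theta_0$ on $\bigcup I_j$ and is so large at $\rho_1,\rho_2$ that $a-\theta\zeta<0$ there. The functions $a^+=a+\theta_0\zeta$ and $a^-=a-\theta\zeta$ satisfy
\[
\pm\mathcal F(a^\pm)\ge\theta_0/2,\quad a^+>\max(a^-,0)\ \mbox{ on }\overline B\times I,\qquad a^-<0\ \mbox{ on }\partial(B\times I).
\]

{\it Step 2: barriers.} Write $x=(x_1,z,y)\in\R\times\R^m\times\R$. For small $\eps>0$ set
\[
\rho=\eps y,\qquad\xi=\frac{x_1}{\eps\sqrt{1-\eps^2W(z,\rho)}},\qquad
D_t=\Big\{|z|<1,\ \rho_1<\rho<\rho_2,\ |\xi|<\frac\pi2\Big\},
\]
and
\[
f(u)=\eps^{-2}u+\delta\Big(\frac\pi4+\frac{3\pi}8u^2\Big).
\]
Let $b^\pm(\xi,z,\rho)$ be the solution, orthogonal to $\cos\xi$ and vanishing at $\xi=\pm\pi/2$, of
\[
b^\pm_{\xi\xi}+b^\pm=(Wa^\pm-\Delta_za^\pm)\cos\xi-\delta\Big(\frac\pi4+\frac{3\pi}8(a^\pm)^2\cos^2\xi\Big)-\frac\pi4\mathcal F(a^\pm).
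\]
It exists because the right side is orthogonal to $\cos\xi$; the integrals of $\cos$, $\cos^2$, $\cos^3$ over $(-\pi/2,\pi/2)$ are $2$, $\pi/2$, $4/3$. It is smooth, independent of $\eps$, and satisfies $|b^\pm|\le C\cos\xi$. Define
\[
u^+=a^+\cos\xi+\eps^2b^+,\qquad u^-=a^-\cos\xi+\eps^2b^--\eps^3 .
\]
The first and second derivatives of $\xi$ in $(z,y)$ are $O(\eps^2)$. So for a fixed smooth $\Phi(\xi,z,\rho)$,
\[
\Delta_x\Phi=(\eps^{-2}+W)\Phi_{\xi\xi}+\Delta_z\Phi+O(\eps^2).
\]
It follows that
\[
-\Delta u^\pm-f(u^\pm)=\frac\pi4\mathcal F(a^\pm)+O(\eps)\quad\mbox{in }D_t .
\]
We fix $\eps$ so small that $u^+$ is a strict super-solution, $u^-$ is a sub-solution, $u^+\ge\max(u^-,0)$ in $D_t$, $u^-<0$ on $\partial D_t$, and
\begin{equation}\label{axis}
u^+(0,0,y)\le M_t(\rho)+\frac\eta4\ \ (\rho\in I),\qquad u^-(0,0,y)\ge M_t(\rho)-\frac\eta4\ \ \Big(\rho\in\bigcup I_j\Big).
\end{equation}

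{\it Step 3: the domain.} The set $D_t$ is defined by $\psi_1,\psi_2,\psi_3<0$, where
\[
\psi_1=|z|^2-1,\quad\psi_2=(\eps y-\rho_1)(\eps y-\rho_2),\quad\psi_3=x_1^2-\frac{\pi^2\eps^2}4\big(1-\eps^2W(z,\eps y)\big).
\]
These functions are convex, and the sum of their Hessians is positive definite. Hence $\sum_ie^{K\psi_i}$ has positive definite Hessian for $K>0$. For a fixed large $K$ the set
\[
\Omega_t=\Big\{x\in D_t:\ \sum_ie^{K\psi_i}<1\Big\}
\]
contains the compact set $\{u^-\ge0\}$. It is smooth, uniformly convex, compactly contained in $D_t$, and depends smoothly on $t$.

Monotone iteration starting from $u^+$ stays above the two sub-solutions $0$ and $u^-$. It gives a smooth solution $u_t$ of $(P_1)$ in $\Omega_t$ with $u^-\le u_t\le u^+$. By convexity, $(-\Delta-f'(u_t))(u^+-u_t)>0$. Testing with the first eigenfunction shows that $u_t$ is strictly stable. The implicit function theorem continues $u_t$ to strictly stable solutions in nearby domains, and these are unique by Lemma \ref{comp}(1). So $u_t$ depends continuously on $t$.

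{\it Step 4: equal heights.} Let $m_j(t)=\max\{u_t(0,0,y):\eps y\in I_j\}$. By (\ref{axis}) these points lie in $\Omega_t$, and $|m_j(t)-M_0-\eta t_j|\le\eta/4$. Thus the continuous map
\[
t\mapsto\big(2+t_j-(m_j(t)-M_0)/\eta\big)_{1\le j\le k}
\]
sends $[1,3]^k$ into itself. At a fixed point, $m_j=M_0+2\eta$ for every $j$. On the rest of the $y$-axis, $u_t\le M_0+\eta/4$.

The domain is convex and even in $x_1$ and in each $z_i$. By the moving plane theorem \cite{GNN}, all critical points of $u_t$ lie on the $y$-axis. Hence $\max u_t=M_0+2\eta$, and this value is attained over each $I_j$. Since $u_t$ is real analytic and not constant on the axis, it is attained only finitely many times. $\Box$

\medskip
To adjust a solution near its maxima we change its boundary values. This rests on the Runge property, which we prove by the usual duality argument \cite{L}.

\begin{lemma}\label{runge}
Let $u\in C^\infty(\overline\Omega)$ be a strictly stable solution, with $f$ smooth, and let $L=-\Delta-f'(u)$. At finitely many distinct points $p_j\in\Omega$, one can prescribe the value, the gradient and the trace-free part of the Hessian of a function $h\in C^\infty(\overline\Omega)$ with $Lh=0$.
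\end{lemma}
{\bf Proof.} Otherwise all such $h$ are annihilated by a nonzero distribution $T=\sum T_j(\partial)\delta_{p_j}$, where the $T_j$ are harmonic polynomials of degree at most two. Let $\Gamma$ solve $L\Gamma=T$ with zero boundary values. Green's formula gives $\int_{\partial\Omega}h\,\partial_\nu\Gamma=0$. The boundary values of $h$ are arbitrary, so $\partial_\nu\Gamma=0$. By unique continuation $\Gamma$ is supported in $\{p_j\}$. If $\Gamma\ne0$ near $p_j$, the top order part of $T_j$ is a nonzero multiple of the Laplacian, which is impossible. Hence $\Gamma=0$ and $T=0$, a contradiction. $\Box$

\medskip
Adding such functions to the solution of the Dirichlet problem gives a linear operator $S$ such that $h=S(\varrho,J)$ satisfies
\begin{equation}\label{S}
Lh=\varrho\ \mbox{ in }\Omega,\qquad(h(p_j),\nabla h(p_j))=J_j\quad(1\le j\le k).
\end{equation}
It is bounded into $W^{2,2N}(\Omega)\subset C^{1,1/2}(\overline\Omega)$ for $\varrho\in L^{2N}$, and into $C^{2,1/2}(\overline\Omega)$ for $\varrho\in C^{1/2}$.

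The boundary condition is restored as follows. Let $u$ be a smooth solution of $(P_1)$ in a uniformly convex domain. By Hopf's lemma we can fix a small regular value $\tau>0$ such that $\{u>\tau\}$ is uniformly convex. Suppose $-\Delta v=\tilde f(v)$ in $\Omega$, that $(u-v)^+$ is uniformly small, and that $v-u$ is uniformly small on $\{u\le2\tau\}$ and smooth and small in $C^2$ near $\{u=\tau\}$. Then $\{v>\tau\}$ is a smooth uniformly convex domain. In it, $v-\tau$ solves $(P_1)$ with nonlinearity $\tilde f(\cdot+\tau)$. We call this operation {\it trimming}. It preserves strict stability.

\begin{theorem}\label{peaks}
Let $N\ge8$ and $k\ge1$. There are a smooth bounded uniformly convex domain $\Omega\subset\R^N$ and a quadratic polynomial $f$ with positive coefficients such that $(P_1)$ has a smooth, strictly stable minimal solution which attains its maximum at exactly $k$ points. Its Hessian is negative definite at each of them.
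\end{theorem}
{\bf Proof.} Let $u$ be given by Lemma \ref{thin}, let $M=\max u$, and choose $k$ maximum points $p_1,\dots,p_k$. By Lemma \ref{runge} there is $h$ with $Lh=0$, with $h=-1$ at the other maximum points, and with
\[
h(p_j)=0,\qquad\nabla h(p_j)=0,\qquad D^2h(p_j)=-{\rm Id}-\frac N{f(M)}D^2u(p_j).
\]
Indeed, the last matrix is trace-free, and $h(p_j)=0$ forces $\Delta h(p_j)=0$. For small $s>0$ the contraction principle solves $w=sh+S(\frac12f''w^2,0)$, with $w=sh+O(s^2)$ in $C^{2,1/2}$. Then $v=u+w$ is a strictly stable solution of $-\Delta v=f(v)$. With $r=|x-p_j|$,
\[
v-M=\Big(1-\frac{sN}{f(M)}\Big)(u-M)-\frac s2r^2+O(sr^3+s^2r^2)\le-\frac s4r^2
\]
in a neighborhood of $p_j$ independent of $s$. Outside these neighborhoods $v<M$ for small $s$. After trimming we obtain the required solution. It is minimal by Lemma \ref{comp}(1). $\Box$

\section{Stable modifications near the maxima}

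In this section we change $f$ near the maximum value of the solution and keep track of stability.

\begin{definition}
A triple $(\Omega,f,u)$ is {\it $k$-admissible} if
\begin{enumerate}
\item $\Omega$ is smooth, bounded and uniformly convex;
\item $f\in C^\infty(\R)$ is convex, $f(0)>0$, $f'(0)>0$, and $f''$ has compact support;
\item $u$ is a smooth strictly stable solution of $(P_1)$ whose maximum $M$ is attained at exactly $k$ points $p_j$;
\item $f(M)=1$, and the matrices $A_j=-D^2u(p_j)$ are positive definite.
\end{enumerate}
\end{definition}
Note that ${\rm tr}\,A_j=1$. The condition $f(M)=1$ is a normalization, reached by passing to $u/c$ and $f(c\,\cdot)/c$ with $c=f(M)$. Admissible triples exist by Theorem \ref{peaks}, after cutting off $f''$ outside the range of $u$.

Let $\cN\sigma$ be the Newtonian potential of $\sigma$ in $\R^N$, so that $-\Delta\cN\sigma=\sigma$. Put $Q_A(X)=\frac12AX\cdot X$ and
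\[
\mathcal E_R=\{e\in C^1(\overline B_R):\ e(0)=0,\ \nabla e(0)=0\}.
\]

\begin{definition}\label{cap}
Let $G\in C^\infty(\R)$ be convex and vanish on $(-\infty,-1]$. Let $A$ be positive definite with trace one. A {\it stable $G$-cap} of radius $R$ for $A$ assigns to each $e$ in a closed ball about $0$ in $\mathcal E_R$ an affine function $\ell_e$ and a function $\sigma_e$ supported in $\overline B_R$ such that, with $Z_e=-Q_A+\ell_e+\cN\sigma_e$:
\begin{enumerate}
\item $\sigma_e=G(Z_e+e)$ in $B_R$, and $Z_e\le-2$ outside $B_R$;
\item the maps $e\mapsto\ell_e$ and $e\mapsto|X|^2\sigma_e\in L^\infty$ are bounded and continuous;
\item for some $c>0$ independent of $e$, and all $\varphi\in C_c^\infty(\R^N)$,
\begin{equation}\label{margin}
\int_{\R^N}|\nabla\varphi|^2\ge\int_{B_R}G'(Z_e+e)\varphi^2+c\int_{\R^N}\frac{\varphi^2}{1+|X|^2}.
\end{equation}
\end{enumerate}
\end{definition}

\begin{theorem}\label{glue}
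Let $(\Omega,f,u)$ be $k$-admissible, and suppose each $A_j$ has a stable $G$-cap $(\ell^j_e,\sigma^j_e,Z^j_e)$ of radius $R$. Set
\[
f_\eps(t)=f(t)+G\big((t-M)/\eps^2\big),\qquad d(x)=\min_j|x-p_j| .
\]
For small $\eps$ there is a strictly stable solution $v\in H^1(\Omega)$ of $-\Delta v=f_\eps(v)$, smooth away from the $p_j$, such that
\begin{enumerate}
\item $\eps^{-2}(v(p_j+\eps X)-M)=Z^j_{e_j}(X)+e_j(X)$, where $e_j\to0$ in $C^1_{loc}(\R^N)$ as $\eps\to0$ and $e_j|_{B_R}\in\mathcal E_R$;
\item $v\le M-\eps^2$ and $|v-u|\le C\eps$ where $d\ge R\eps$;
\item $v\ge u-C\eps$ in $\Omega$, and $v\to u$ in $C^2_{loc}(\Omega\setminus\{p_1,\dots,p_k\})$.
\end{enumerate}
In particular $v$ can be trimmed.
\end{theorem}
{\bf Proof.} {\it Existence.} Consider the closed convex set of all $(h,e_1,\dots,e_k)$ with $h\in C(\overline\Omega)$, $\|h\|_\infty\le\eps^{1/2}$, and $e_j$ in the ball on which the $j$-th cap is defined. For such an element put $\ell_j=\ell^j_{e_j}$ and
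\[
P_j(x)=\eps^2(\cN\sigma^j_{e_j})\Big(\frac{x-p_j}\eps\Big),\qquad P=\sum_jP_j .
\]
Since $0\le\sigma^j_e\le C|X|^{-2}$, we have
\[
0\le\cN\sigma^j_e\le C\big(1+\log^+|X|^{-1}\big)(1+|X|)^{2-N}.
\]
Hence $\|P\|_{L^{2N}}\le C\eps^2$, and $P\le C\eps^2$ where $d\ge R\eps$. Also $P-P_j=O(\eps^N)$ in $C^2$ on a fixed neighborhood of $p_j$. As $f'$ and $f''$ are bounded,
\[
\varrho:=f(u+P+h)-f(u)-f'(u)h
\]
satisfies $|\varrho|\le C(P+h^2)$, so $\|\varrho\|_{L^{2N}}\le C\eps$.

Let $\tilde h=S(\varrho,J)$, with $S$ as in (\ref{S}) and $J$ chosen so that $\tilde h+P-P_j$ has value $\eps^2\ell_j(0)$ and gradient $\eps\nabla\ell_j$ at $p_j$. Then $\|\tilde h\|_{C^{1,1/2}}\le C\eps$. Define
\[
\tilde e_j(X)=\eps^{-2}\big[(u+\tilde h+P-P_j)(p_j+\eps X)-M\big]+Q_{A_j}(X)-\ell_j(X).
\]
This function and its gradient vanish at $0$. Taylor's formula for $u$ and the bound on $\tilde h$ give, for each fixed $R'$,
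\[
\|\tilde e_j\|_{C^{1,1/2}(B_{R'})}\le C_{R'}\eps^{1/2}.
\]
For small $\eps$ the map $(h,e_j)\mapsto(\tilde h,\tilde e_j)$ therefore sends our set into a compact subset of itself. It is continuous by Definition \ref{cap}(2). Schauder's theorem gives a fixed point. We extend $e_j$ beyond $B_R$ by $\tilde e_j$ and set $v=u+P+h$. Then (1) holds, and
\[
-\Delta v=f(v)+\sum_j\sigma^j_{e_j}\big((x-p_j)/\eps\big).
\]

We have $u\le M-cd^2$ and $|h|\le C\eps^2+C\eps d$ in $\Omega$. So $v\le M-\eps^2$ where $d\ge R'\eps$, if $R'$ is a large constant. The same holds for $R\eps\le d\le R'\eps$, by (1) and the bound $Z_e^j\le-2$. Thus $G((v-M)/\eps^2)$ vanishes for $d\ge R\eps$, and Definition \ref{cap}(1) gives $-\Delta v=f_\eps(v)$ in $\Omega$. The other assertions in (2) and (3) follow from the bounds on $P$ and $h$ and from interior regularity.

{\it Stability.} Choose smooth functions with $\chi_0^2+\dots+\chi_k^2=1$ such that, for $j\ge1$, $\chi_j=1$ on $B_{\eps^{1/2}}(p_j)$ and $\chi_j$ is supported in $B_{\eps^{1/4}}(p_j)$. Taking them to be functions of $\log d/\log\eps$ near each $p_j$, we get
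\[
\sum_j|\nabla\chi_j|^2\le\frac{C}{(\log\eps)^2(\eps^2+d^2)} .
\]
The form $\mathcal Q(\varphi)=\int_\Omega|\nabla\varphi|^2-f_\eps'(v)\varphi^2$ satisfies
\[
\mathcal Q(\varphi)=\sum_{j=0}^k\mathcal Q(\chi_j\varphi)-\int_\Omega\sum_{j=0}^k|\nabla\chi_j|^2\varphi^2 .
\]
For $j\ge1$, inequality (\ref{margin}) and scaling give
\[
\mathcal Q(\chi_j\varphi)\ge\int_\Omega\Big(\frac c{\eps^2+d^2}-\sup f'\Big)\chi_j^2\varphi^2\ge\frac c2\int_\Omega\frac{\chi_j^2\varphi^2}{\eps^2+d^2}.
\]
On the support of $\chi_0$ we have $f_\eps'(v)=f'(u)+O(\eps)$. The strict stability of $u$ and Hardy's inequality at each $p_j$ give
\[
\mathcal Q(\chi_0\varphi)\ge c\int_\Omega|\nabla(\chi_0\varphi)|^2\ge c'\int_\Omega\frac{\chi_0^2\varphi^2}{d^2}.
\]
Adding these estimates, we obtain $\mathcal Q(\varphi)\ge c''\int_\Omega\varphi^2/(\eps^2+d^2)$ for small $\eps$. $\Box$

\medskip
The singular profile of the next section is radial, while the matrices $A_j$ of a thin domain are far from isotropic. We use bounded caps to make them nearly isotropic. Let $\varkappa(A)$ be the ratio of the largest to the smallest eigenvalue of $A$.

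\begin{lemma}\label{round}
For every $k\ge1$ and $\eta>0$ there is a $k$-admissible triple with $\varkappa(A_j)\le1+\eta$ for all $j$.
\end{lemma}
{\bf Proof.} Start with any $k$-admissible triple, and choose $K\ge1+\eta$ with $\varkappa(A_j)\le K$ for all $j$. Fix a smooth convex function $g$ that vanishes on $(-\infty,-1]$, with $g(0)=1$ and $g''$ compactly supported. Below, $A$ is any positive definite matrix with trace one and $\varkappa(A)\le K$. The constants, and the smallness required of $\gamma>0$, depend only on $N$, $K$, $g$ and $\eta$. Choose $R$ so that $Q_A(X)\ge3|X|^2/R^2$ for all such $A$.

For $\sigma\in L^\infty(B_R)$ let $-\ell[\sigma]$ be the affine Taylor polynomial of $\cN\sigma$ at $0$. If $\gamma$ is small and $\|e\|_{C^1}\le1$, the equation
\[
\sigma=\gamma g\big(-Q_A+e+\ell[\sigma]+\cN\sigma\big)\quad\mbox{in }B_R
\]
is solved by contraction in $L^\infty(B_R)$. The solution $\sigma_e$ is $O(\gamma)$ and depends continuously on $e$. Put $\ell_e=\ell[\sigma_e]$. Outside $B_R$ we have $Z_e\le-3|X|^2/R^2+C\gamma|X|\le-2$. Inequality (\ref{margin}) for $G=\gamma g$ follows from Hardy's inequality, since $G'\le C\gamma$. So we have a stable $\gamma g$-cap, and $Z_e(0)=0$, $\nabla Z_e(0)=0$.

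For $e=0$ we have $Z_0=-Q_A+O(\gamma)$ in $C^1(\overline B_R)$. Hence $\sigma_0=\gamma g(-Q_A)+O(\gamma^2)$ in $C^1(\R^N)$, and
\[
-D^2Z_0=A-\gamma D^2\cN[g(-Q_A)]+O(\gamma^2)
\]
uniformly. In particular $Z_0$ is uniformly concave.

Take coordinates with $A={\rm diag}(a_1,\dots,a_N)$ and $a_1\ge\dots\ge a_N$. The function $g(-Q_A)$ is a smooth compactly supported radial function of $A^{1/2}X$, equal to $1$ at the origin. The operator $-\partial_i\partial_l\cN$ has symbol $\xi_i\xi_l/|\xi|^2$. Fourier inversion at $0$, with the substitution $\xi\mapsto A^{1/2}\xi$, gives
\[
-D^2\cN[g(-Q_A)](0)={\rm diag}(a_in_i),\qquad n_i=\int_{S^{N-1}}\frac{\theta_i^2}{A\theta\cdot\theta}\,d\theta,
\]
where $d\theta$ is the normalized measure. If $\theta'$ is $\theta$ with its $i$-th and $l$-th coordinates exchanged, then
\[
n_l-n_i=\frac{a_i-a_l}2\int_{S^{N-1}}\frac{(\theta_i^2-\theta_l^2)^2}{(A\theta\cdot\theta)(A\theta'\cdot\theta')}\,d\theta .
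\]
So $c(a_i-a_l)\le n_l-n_i\le C(a_i-a_l)$ for $i<l$. For small $\gamma$ the numbers $a_i(1+\gamma n_i)$ are therefore still nonincreasing in $i$, and
\begin{equation}\label{contract}
\varkappa(-D^2Z_0(0))-1=\frac{a_1(1+\gamma n_1)}{a_N(1+\gamma n_N)}-1+O(\gamma^2)\le(1-c\gamma)(\varkappa(A)-1)+C\gamma^2 .
\end{equation}

Now apply Theorem \ref{glue} with $G=\gamma g$. The solution $v$ is bounded, hence smooth. The functions $U_j=\eps^{-2}(v(p_j+\eps X)-M)$ solve $-\Delta U_j=f(M+\eps^2U_j)+\gamma g(U_j)$ and converge locally uniformly to $Z^j_0$. So they converge in $C^2_{loc}$. For small $\eps$ they are uniformly concave in $B_R$, and they vanish at $0$ together with their gradient. By Theorem \ref{glue}(2), the maximum points of $v$ are exactly the $p_j$.

After trimming and normalizing we have a new $k$-admissible triple, with matrices $A_j'$. Fix $\gamma$ with $C\gamma<c\eta/2$ in (\ref{contract}), and then take $\eps$ small. This gives
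\[
\varkappa(A_j')-1-\frac\eta2\le(1-c\gamma)\Big(\varkappa(A_j)-1-\frac\eta2\Big).
\]
In particular $\varkappa(A_j')\le K$, so the step can be repeated with the same $\gamma$. Finitely many steps prove the lemma. $\Box$

\section{The extremal solution can blow up at $k$ points in dimensions $N\ge10$}

From now on $N\ge10$, that is,
\begin{equation}\label{ten}
2(N-2)\le\frac{(N-2)^2}4 .
\end{equation}
Choose a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,-1]$, $\chi=1$ on $[1,\infty)$ and $\int_\R(1-\chi(t))\exp(t)\,dt=1$. Define
\[
G(t)=\int_{-\infty}^t\chi(s)\exp(s)\,ds .
\]
Then $G$ is convex, and
\begin{equation}\label{G}
G'(t)\le\exp(t)\le1+G(t),\qquad G''(t)\le C\exp(t),\qquad1+G(t)=\exp(t)\ \mbox{ for }t\ge1 .
\end{equation}
Write $r=|X|$ and $V_0=\log(2(N-2)/r^2)$, so that $-\Delta V_0=\exp V_0$. Let $V$ be the radial solution of $-\Delta V=1+G(V)$ that equals $V_0$ for small $r$. It is decreasing, exists for all $r>0$, and tends to $-\infty$. The function $V+r^2/(2N)-\cN G(V)$ is radial and harmonic, with a removable singularity at $0$. Hence
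\begin{equation}\label{Vrep}
V=-\frac{r^2}{2N}+c_0+\cN G(V)
\end{equation}
for a constant $c_0$. Fix $R$ such that $V\le-3-r^2/(4N)$ for $r\ge R$. We claim that
\begin{equation}\label{Vbound}
\exp V\le\frac{2(N-2)}{r^2}.
\end{equation}
Indeed, by (\ref{G}) the difference $w=V-V_0$ satisfies $-\Delta w\ge w\exp V_0$. In the variable $s=\log r$ this reads $w''+(N-2)w'+2(N-2)w\le0$. By (\ref{ten}) the operator is a product of two real first order factors. Since $w=0$ near $s=-\infty$, two integrations give $w\le0$.

Put $q=G'(V)$ and $\alpha=1/N$. Then $0\le q\le2(N-2)/r^2$, with equality in the upper bound near $0$, and $q=0$ outside $B_R$. In the next lemma the spherical harmonics of degrees $0$ and $1$ are compensated by free parameters, as in \cite{DD}.

\begin{lemma}\label{linear}
For $\varrho$ supported in $\overline B_R$ with $\|\varrho\|:=\|r^{2-\alpha}\varrho\|_\infty<\infty$, there are a function $\psi$ and an affine function $\ell$, both linear in $\varrho$, such that
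\[
\psi=\ell+\cN(q\psi+\varrho),\qquad|\psi|\le C\|\varrho\|(r^\alpha+r),\qquad|\ell|\le C\|\varrho\|(1+r)\quad\mbox{in }\R^N .
\]
\end{lemma}
{\bf Proof.} The projections onto spherical harmonics of degrees $0$ and $1$ are bounded in this norm, so we may treat these modes separately.

Let $\varrho=\varrho_l(r)Y(\theta)$, with $Y$ of degree $l\in\{0,1\}$. We solve $-\Delta\psi-q\psi=\varrho$ with $\psi=\psi_l(r)Y$. Near the origin the equation is
\[
(\partial_s+\mu_1)(\partial_s+\mu_2)\psi_l=-r^2\varrho_l,\qquad s=\log r,
\]
where $\mu_1+\mu_2=N-2$, and $\mu_1\mu_2$ equals $2(N-2)$ if $l=0$ and $N-3$ if $l=1$. In both cases $\mu_1,\mu_2>0$. Integrating twice from $s=-\infty$ gives a solution with $|\psi_l|+r|\psi_l'|\le C\|\varrho\|r^\alpha$ near $0$. We continue it to all $r$. Outside $B_R$ the function $\psi$ is harmonic, so it is bounded by $C\|\varrho\|r^l$ there. Thus $\psi-\cN(q\psi+\varrho)$ is harmonic in $\R^N$ with at most linear growth. It is the required $\ell$.

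Now let $\varrho$ contain only degrees $l\ge2$, and write $|\varrho|_r$ for the $L^2(S^{N-1})$ norm of $\varrho(r\,\cdot)$. On degree $l$ the operator $\cN$ has the kernel
\[
\frac1{2l+N-2}\,\frac{\min(r,t)^l}{\max(r,t)^{l+N-2}}
\]
with respect to $t^{N-1}dt$, and this kernel decreases with $l$. So if $|\varrho|_t\le t^{\alpha-2}$ for all $t$, Minkowski's inequality gives
\[
|\cN\varrho|_r\le\frac1{N+2}\int_0^\infty\frac{\min(r,t)^2}{\max(r,t)^N}\,t^{\alpha+N-3}\,dt=\frac{r^\alpha}{(N+\alpha)(2-\alpha)} .
\]
Since $(N+\alpha)(2-\alpha)>2N-1>2(N-2)$, the map $\psi\mapsto\cN(q\psi)$ is a contraction on these modes for the norm $\sup_rr^{-\alpha}|\psi|_r$. We obtain a solution with $\ell=0$ and $|\psi|_r\le C\|\varrho\|r^\alpha$. Interior estimates for $-\Delta\psi=q\psi+\varrho$ on the annuli $\{r/2<|X|<2r\}$ give the pointwise bound. $\Box$

\begin{lemma}\label{singcap}
If $A$ has trace one and is close enough to ${\rm Id}/N$, then it has a stable $G$-cap of radius $R$ with $Z_e+e=V+O(r^\alpha)$ in $B_R$.
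\end{lemma}
{\bf Proof.} Suppose $|A-{\rm Id}/N|\le\eta$ and $\|e\|_{C^1}\le\eta$, with $\eta$ small. Put $\hat e=e+r^2/(2N)-Q_A$, so that $|\hat e|\le C\eta r^\alpha$ in $B_R$. Write $\|\psi\|_*=\|r^{-\alpha}\psi\|_{L^\infty(B_R)}$. For $\|\psi\|_*\le1$ define
\[
\varrho[\psi]=G(V+\hat e+\psi)-G(V)-q\psi\quad\mbox{in }B_R,
\]
extended by zero. By (\ref{G}) and (\ref{Vbound}),
\[
\|\varrho[0]\|\le C\eta,\qquad\|\varrho[\psi_1]-\varrho[\psi_2]\|\le C\big(\eta+\|\psi_1\|_*+\|\psi_2\|_*\big)\|\psi_1-\psi_2\|_* .
\]
Lemma \ref{linear} and the contraction principle give $\psi$ and $\ell$, continuous in $e$, with
\[
\psi=\ell+\cN(q\psi+\varrho[\psi]),\qquad|\psi|\le C\eta(r^\alpha+r).
\]
Set $\sigma_e=G(V+\hat e+\psi)$ in $B_R$ and $\ell_e=c_0+\ell$. By (\ref{Vrep}),
\[
Z_e=V+\frac{r^2}{2N}-Q_A+\psi .
\]
Thus $Z_e+e=V+\hat e+\psi$ in $B_R$, while $Z_e\le V+C\eta r^2\le-2$ outside $B_R$. This is the first condition of Definition \ref{cap}. The second follows from (\ref{G}) and (\ref{Vbound}). The same bounds and (\ref{ten}) give
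\[
G'(Z_e+e)\le\frac{2(N-2)}{r^2}\exp(C\eta r^\alpha)\le\frac{(N-2)^2}{4r^2}+C'\eta\,r^{\alpha-2}\quad\mbox{in }B_R .
\]
If $C'\eta\le\alpha^2R^{-\alpha}/8$, the improved Hardy inequality (\ref{hardy}) of the appendix yields (\ref{margin}). $\Box$

\medskip
We can now prove the main result.

\begin{theorem}\label{main}
Let $N\ge10$ and $k\ge1$. There are a smooth bounded uniformly convex domain $\Omega\subset\R^N$, a function $f$ satisfying (\ref{hyp}), and distinct points $p_1,\dots,p_k\in\Omega$ such that the extremal solution $u^*$ belongs to $H^1_0(\Omega)\cap C^\infty(\overline\Omega\setminus\{p_1,\dots,p_k\})$ and
\[
u^*(x)=-2\log|x-p_j|+O(1)\quad\mbox{as }x\to p_j,\qquad j=1,\dots,k .
\]
In particular, the blow-up set of $u^*$ has exactly $k$ points. Moreover $u^*$ is strictly stable, and $f(t)=c_1e^t+c_2t+c_3$ for large $t$, with $c_1>0$.
\end{theorem}
{\bf Proof.} By Lemmas \ref{round} and \ref{singcap} there is a $k$-admissible triple all of whose matrices $A_j$ have the singular caps just constructed. Fix a small $\eps$, let $v$ and $f_\eps$ be given by Theorem \ref{glue}, and trim at a level $\tau$. Define
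\[
\hat\Omega=\{v>\tau\},\qquad\hat v=\eps^{-2}(v-\tau),\qquad\hat f(t)=\eps^{-2}f_\eps(\tau+\eps^2t).
\]
The domain $\hat\Omega$ is smooth and uniformly convex, and contains the $p_j$. The function $\hat f$ is smooth and convex on $\R$, with $\hat f(0)>0$ and $\hat f'(0)>0$. For large $t$ it is a positive multiple of $e^t$ plus an affine function. So it satisfies (\ref{hyp}).

The function $\hat v\in H^1_0(\hat\Omega)$ is a positive strictly stable solution of $-\Delta\hat v=\hat f(\hat v)$, smooth away from the $p_j$. By Theorem \ref{glue}(1) and Lemma \ref{singcap}, $\hat v=-2\log|x-p_j|+O(1)$ near $p_j$. Hence $\hat f(\hat v)+\hat f'(\hat v)\le Cd^{-2}$. Lemma \ref{comp}(2) shows that $\lambda^*=1$ and $u^*=\hat v$ for the pair $(\hat\Omega,\hat f)$. $\Box$

\begin{remark}
The nonlinearity in Theorem \ref{main} is constructed together with the domain. The theorem does not decide whether several blow-up points can occur in a convex domain for the particular function $f(u)=e^u$. Theorem \ref{peaks} leaves open the dimensions $3\le N\le7$. The restriction $N\ge8$ comes from the estimate $s^{m+1}=o(s^6)$ used for (\ref{muexp}).
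\end{remark}

\section{Appendix: An improved Hardy inequality}

The inequality used in Section 5 keeps the sharp Hardy constant in a ball and adds a remainder there, for functions that need not vanish on the boundary of that ball. The price is a smaller constant outside. We obtain it by the method of Bessel pairs of Ghoussoub and Moradifam \cite{GM}.

\begin{theorem}
Let $N\ge4$, $0<\alpha\le1$ and $R>0$. For all $\varphi\in C_c^\infty(\R^N)$,
\begin{equation}\label{hardy}
\int_{\R^N}|\nabla\varphi|^2\ge\int_{B_R}\Big(\frac{(N-2)^2}4+\frac{\alpha^2}4\frac{r^\alpha}{R^\alpha}\Big)\frac{\varphi^2}{r^2}+\frac{(N-2)^2-\alpha^2}4\int_{\R^N\setminus B_R}\frac{\varphi^2}{r^2}.
\end{equation}
\end{theorem}
{\bf Proof.} Put $\theta(r)=\frac\alpha2\min(r/R,1)^\alpha$ and $\beta=\frac{N-2}2+\theta$, and let
\[
W(r)=\frac{(N-2)\beta-\beta^2+r\beta'}{r^2}=\frac1{r^2}\Big(\frac{(N-2)^2}4-\theta^2+r\theta'\Big).
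\]
This is the weight for which $y=\exp(-\int\beta\,dr/r)$ solves $y''+\frac{N-1}ry'+Wy=0$. Expanding the square and integrating by parts gives
\[
0\le\int_{\R^N}\Big|\nabla\varphi+\beta\frac X{r^2}\varphi\Big|^2=\int_{\R^N}|\nabla\varphi|^2-\int_{\R^N}W\varphi^2 .
\]
For $r<R$ we have $r\theta'-\theta^2=\theta(\alpha-\theta)\ge\frac{\alpha^2}4(r/R)^\alpha$. For $r>R$ we have $r\theta'-\theta^2=-\alpha^2/4$. This proves (\ref{hardy}). $\Box$

\begin{thebibliography}{99}

\bibitem{B} H. Brezis, Is there failure of the inverse function theorem?, in: Morse Theory, Minimax Theory and Their Applications to Nonlinear Differential Equations, International Press, 2003, 23--33.

\bibitem{BCMR} H. Brezis, T. Cazenave, Y. Martel, A. Ramiandrisoa, Blow up for $u_t-\Delta u=g(u)$ revisited, Adv. Differential Equations 1 (1996), 73--90.

\bibitem{BV} H. Brezis, J. L. V\'azquez, Blow-up solutions of some nonlinear elliptic problems, Rev. Mat. Univ. Complut. Madrid 10 (1997), 443--469.

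\bibitem{CC} X. Cabr\'e, S. Chanillo, Stable solutions of semilinear elliptic problems in convex domains, Selecta Math. 4 (1998), 1--10.

\bibitem{CFRS} X. Cabr\'e, A. Figalli, X. Ros-Oton, J. Serra, Stable solutions to semilinear elliptic equations are smooth up to dimension 9, Acta Math. 224 (2020), 187--252.

\bibitem{DD} J. D\'avila, L. Dupaigne, Perturbing singular solutions of the Gelfand problem, Commun. Contemp. Math. 9 (2007), 639--680.

\bibitem{DG} F. De Regibus, M. Grossi, On the number of critical points of stable solutions in bounded strip-like domains, J. Differential Equations 306 (2022), 1--27.

\bibitem{Du} L. Dupaigne, Stable Solutions of Elliptic Partial Differential Equations, Chapman \& Hall/CRC, 2011.

\bibitem{FF} A. Figalli, F. Franceschini, Stable semilinear elliptic equations: $\varepsilon$-regularity \`a la Brezis and dimensional bounds for the singular set, arXiv:2606.21546.

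\bibitem{GM} N. Ghoussoub, A. Moradifam, Bessel pairs and optimal Hardy and Hardy--Rellich inequalities, Math. Ann. 349 (2011), 1--57.

\bibitem{GNN} B. Gidas, W.-M. Ni, L. Nirenberg, Symmetry and related properties via the maximum principle, Comm. Math. Phys. 68 (1979), 209--243.

\bibitem{GG} F. Gladiali, M. Grossi, On the number of critical points of solutions of semilinear equations in $\R^2$, Amer. J. Math. 144 (2022), 1221--1240.

\bibitem{HNS} F. Hamel, N. Nadirashvili, Y. Sire, Convexity of level sets for elliptic problems in convex domains or convex rings: two counterexamples, Amer. J. Math. 138 (2016), 499--527.

\bibitem{JL} D. D. Joseph, T. S. Lundgren, Quasilinear Dirichlet problems driven by positive sources, Arch. Rational Mech. Anal. 49 (1973), 241--269.

\bibitem{L} P. D. Lax, A stability theorem for solutions of abstract differential equations, and its application to the study of the local behavior of solutions of elliptic equations, Comm. Pure Appl. Math. 9 (1956), 747--766.

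\bibitem{M} A. Moradifam, On the critical dimension of a fourth order elliptic problem with negative exponent, J. Differential Equations 248 (2010), 594--616; arXiv:0905.1940.

\bibitem{W} K. Wang, Partial regularity of stable solutions to the Emden equation, Calc. Var. Partial Differential Equations 44 (2012), 601--610.

\bibitem{YZ} B. Yu, Y. Zhou, Singular extremal solutions on thin ellipsoids with varying nonlinearities, arXiv:2609.06673.

\bibitem{Pre} A sufficient condition for singular extremal solutions on a prescribed domain, preprint, arXiv:2612.08423.

\end{thebibliography}

\end{document}
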